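# Symplectic actions with fixed points and no momentum map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a symplectic circle action with exactly two fixed points on a closed six-manifold, answering a question of Tolman and of Jang–Tolman. We determine all fixed sets of non-Hamiltonian circle actions in dimension six. In every dimension and for every torus, we determine which isotropy representations at a fixed point force a momentum map to exist.

## 1. Introduction

Ortega and Ratiu [OR] introduced the optimal momentum map to handle two failures of classical reduction: a symplectic action may have singular points, and it may have no momentum map. We study how these failures can occur together. *Which singularities can a torus action on a closed symplectic manifold have if it has no momentum map?*

All actions below are symplectic, and in this section all ambient manifolds are closed and connected. For an action of a torus $T$, put
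$$\mathfrak t_{\rm ham}=\{\xi\in\mathfrak t:\ \iota_\xi\omega\text{ is exact}\}.$$
The action is *Hamiltonian* if $\mathfrak t_{\rm ham}=\mathfrak t$, and *purely non-Hamiltonian* if $\mathfrak t_{\rm ham}=0$.

### Previous results

Frankel [F] proved that a Kähler circle action with a fixed point is Hamiltonian. Tolman and Weitsman [TW] proved the same for semifree symplectic circle actions with isolated fixed points. We will use two further criteria.

**(F1)** (McDuff [Mc].) A circle action is Hamiltonian if some fixed point has no negative weight.

**(F2)** (McDuff [Mc] for $n=2$, Kim [K]; see also Henigman–Karshon [HK].) An effective action of a torus of dimension at least $n-1$ on a $2n$-manifold is Hamiltonian if it has a fixed point.

In the other direction, McDuff [Mc] found a non-Hamiltonian circle action on a six-manifold whose fixed set is a union of tori. Tolman [T] answered the McDuff–Salamon question on isolated fixed points with an example having 32. Jang and Tolman [JT] obtained $2k$ fixed points for every $k\ge5$. Products of these examples give purely non-Hamiltonian actions with fixed points in dimension $2n$, for tori of dimension at most $n/3$.

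Both [T] and [JT] leave open whether there can be exactly two fixed points. Apart from rotations of $S^2$, this requires dimension six and weights $\pm(a,b,-a-b)$, by Kosniowski and Pelayo–Tolman; see [PT].

### New results

**Theorem A.** *Let $(a_1,b_1),\dots,(a_k,b_k)$ be pairs of coprime positive integers, and let $\Sigma_1,\dots,\Sigma_l$ be closed connected orientable surfaces, where $k,l\ge0$. There is an effective non-Hamiltonian circle action on a six-manifold whose fixed set consists of $\Sigma_1,\dots,\Sigma_l$ and $2k$ isolated points with weights $\pm(a_j,b_j,-a_j-b_j)$.*

*The fixed sets of non-Hamiltonian circle actions in dimension six are exactly the finite disjoint unions of closed orientable surfaces and an even number of points.*

In particular, two fixed points occur, with all the weights allowed by [PT].

Next, let $W$ be a symplectic representation of a torus $T$, with weights $w_1,\dots,w_n\in\mathfrak t^*$. Repeated and zero weights are allowed. Let $I$ be the set of indices $i$ for which there is a relation $\sum m_jw_j=0$ with all $m_j\ge0$ and $m_i>0$. Put
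$$\mathfrak k=\bigcap_{i\in I}\ker w_i,\qquad d(W)=|I|-\operatorname{codim}\mathfrak k .$$
The singular reduced space of $W$ at zero has dimension $2d(W)$.

**Theorem B.** *Consider $T$-actions having a fixed point with tangent representation $W$.*

1. *Every such action has $\mathfrak t_{\rm ham}\supset\mathfrak k$. If $d(W)\le1$, every such action is Hamiltonian.*
2. *If $d(W)\ge2$, some such action has $\mathfrak t_{\rm ham}=\mathfrak k$.*

*Thus $W$ forces the existence of a momentum map if and only if $\mathfrak k=\mathfrak t$ or $d(W)\le1$.*

Part 1 follows from (F1) and (F2). The new content is part 2, which shows that there is no other criterion of this kind.

**Theorem C.** *For all $n\ge3$ and $k\ge1$, there is an effective, purely non-Hamiltonian action of $T^{n-2}$ on a $2n$-manifold with exactly $k\,(n-1)!$ fixed points. The weights at each fixed point sum to zero.*

By (F2), the dimension $n-2$ is the largest possible.

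Let $\mathcal N(2n)$ be the set of $k\ge1$ such that some non-Hamiltonian circle action in dimension $2n$ has exactly $k$ fixed points.

**Corollary D.** *We have $\mathcal N(6)=\{2,4,6,\dots\}$ and $\mathcal N(10)=\{6,8,10,\dots\}$. Also $\min\mathcal N(8)=\min\mathcal N(12)=4$, and $\mathcal N(8)$ contains every $k\ge6$.*

### Method

Our basic examples are torus fibrations over surfaces, on which $T$ acts by translating the fibres. The fixed points lie in singular fibres, which are symplectic versions of Mumford's degenerations of abelian varieties [Mu]. The fibre that gives two fixed points also appears in the recent construction of a complex structure on $S^6$ [A].

The main step is to cancel the monodromy of a prescribed singular fibre using only fibres *without* fixed points. The relation among the cusps of a modular curve does this. The two-fixed-point example needs only §§2–5.

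## 2. Fillings and gluing

A *fibre datum* consists of:

- a symplectic vector space $(V,\omega)$ of dimension $2g$;
- a lattice $\Lambda\subset V$ with $\omega(\Lambda,\Lambda)\subset\mathbb Z$;
- a rational isotropic subspace $\mathfrak t\subset V$ with $0<\dim\mathfrak t<g$.

The symplectic orthogonal $\mathfrak t^\perp$ strictly contains $\mathfrak t$. The torus $T=\mathfrak t/(\mathfrak t\cap\Lambda)$ acts freely on $A=V/\Lambda$ by translations. Put
$$\Gamma=\{\gamma\in Sp(V):\ \gamma\Lambda=\Lambda,\ \gamma|_{\mathfrak t}=\mathrm{id}\}.$$
Write $[\gamma]$ for the class of $\gamma$ in the abelianization $\Gamma^{\rm ab}$. For $\gamma\in\Gamma$, define the symplectic $T$-manifold
$$E_\gamma=(A\times\mathbb R^2)\big/\big((x,\rho,\theta)\sim(\gamma x,\rho,\theta+1)\big),\qquad \text{with form }\omega+d\rho\wedge d\theta .$$

A *filling of $\gamma$* is a compact connected symplectic $T$-manifold whose boundary has a collar equivariantly symplectomorphic to $\{\rho_0-\varepsilon<\rho\le\rho_0\}\subset E_\gamma$.

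**Lemma 1.** *Let $X_1,\dots,X_k$ be fillings of $\gamma_1,\dots,\gamma_k$, with $\sum[\gamma_i]=0$. Then the $X_i$ embed disjointly in a closed connected symplectic $T$-manifold. The action is purely non-Hamiltonian, and is free outside the $X_i$.*

*Proof.* The product of the $\gamma_i$ is a product of commutators. So there are a compact connected oriented surface $S$ with $k$ boundary circles and a flat $A$-bundle over $S$, with structure group $\Gamma$, which near the $i$th circle is $\{\rho_0\le\rho<\rho_0+\varepsilon\}\subset E_{\gamma_i}$. Here $d\rho\wedge d\theta$ is positive on each collar. Extend these forms to an area form $\sigma$ on $S$.

Since $\Gamma$ preserves $\omega$ and fixes $\mathfrak t$, the total space carries the symplectic form $\omega+\sigma$ and a free $T$-action. Glue in the $X_i$. For $0\ne\xi\in\mathfrak t$, the form $\iota_\xi\omega$ restricts to a nonzero constant form on a fibre $A$, so it is not exact. ∎

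## 3. Toric fillings

A *cusp* is a pair $(N,Q)$, where $N\subset\Lambda\cap\mathfrak t^\perp$ is a nonzero primitive isotropic sublattice and $Q$ is an inner product on $N_{\mathbb R}$. We require that the linear map $B:V\to N_{\mathbb R}$ defined by
$$Q(Bx,n)=\omega(x,n)\qquad(n\in N)$$
satisfy $B\Lambda\subset N$.

The map $B$ is onto, so $L=B\Lambda$ has finite index in $N$. It vanishes on $N$ and on $\mathfrak t$, so $B^2=0$. Symmetry of $Q$ shows that $1+\theta B$ is symplectic for all real $\theta$. We call $\gamma=1+B\in\Gamma$ the *monodromy* of the cusp.

For $v\in N_{\mathbb Q}$, let $\nu_v=m_v(-v,1)$, with $m_v>0$, be the primitive vector of $N\oplus\mathbb Z$ on the ray through $(-v,1)$. A top-dimensional rational simplex in $N_{\mathbb R}$ is *regular* if the vectors $\nu_v$ of its vertices form a basis of $N\oplus\mathbb Z$.

A convex function $\psi$ on $N_{\mathbb R}$ is *admissible* if:

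- $\psi(v)-\frac12Q(v,v)$ is $L$-periodic;
- the maximal domains on which $\psi$ is affine form a locally finite triangulation by regular simplices.

**Proposition 2.** *A cusp with an admissible function determines a filling $X$ of its monodromy, with the following properties.*

*(a) If $\mathfrak t\not\subset N_{\mathbb R}$, then $X$ has no fixed points.*

*(b) Suppose $\operatorname{rank}N=g$ and $\mathfrak t\subset N_{\mathbb R}$. Each $L$-orbit of $g$-simplices gives one fixed point. Its weights are the restrictions to $\mathfrak t\oplus0$ of the basis dual to the vectors $\nu_v$ of the simplex. If all these weights are nonzero, there are no other fixed points.*

*Proof.* **Coordinates.** On $V\times\mathbb R^2$, define $z$ and $h$ by
$$x=z+\theta Bz,\qquad h=\rho+\tfrac12Q(Bz,Bz).$$
The form $\omega$ in the variable $x$ equals $\omega$ in the variable $z$ plus $Q(B\,dz,Bz)\wedge d\theta$. So in the coordinates $(z,h,\theta)$ the symplectic form is $\omega+dh\wedge d\theta$. The identification defining $E_\gamma$ becomes $(z,h,\theta)\sim(z,h,\theta+1)$.

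Put $\Lambda_0=\Lambda\cap\ker B$ and
$$Y=(V/\Lambda_0)\times\mathbb R\times\mathbb R/\mathbb Z.$$
Translation of $x$ by $\lambda\in\Lambda$ induces a symplectomorphism of $Y$ that depends only on $\ell=B\lambda$:
$$g_\ell(z,h,\theta)=\big(z+\lambda-\theta\ell,\ h+Q(Bz,\ell)+\tfrac12Q(\ell,\ell),\ \theta\big).$$
This is well defined because $\ell\in N\subset\Lambda_0$. We have $E_\gamma=Y/L$.

The torus $H=(N_{\mathbb R}/N)\times\mathbb R/\mathbb Z$ acts freely on $Y$ by translating $z$ and $\theta$. Identify $N_{\mathbb R}$ with its dual by $Q$, and use the convention $\iota_\xi\omega=-d\mu^\xi$. The momentum map of $H$ is then $(Bz,h)$. It is proper and surjective, with connected fibres.

**Cutting.** For each vertex $v$ of the triangulation, the function
$$f_v=m_v\big(h-Q(Bz,v)+\psi(v)\big)$$
generates the circle in $H$ with direction $\nu_v$. The set where all $f_v\ge0$ is the preimage of the locally finite polyhedron
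$$P=\Big\{(u,h):\ h\ge\max_v\big(Q(u,v)-\psi(v)\big)\Big\}.$$
The proper faces of $P$ are dual to the simplices $\Delta$ of the triangulation. Over the interior of the face dual to $\Delta$, the functions $f_v$ that vanish are those with $v\in\Delta$. Their vectors $\nu_v$ are part of a lattice basis.

We may therefore form the symplectic cut $Y_P$ [L, LMTW]. It is obtained from the preimage of $P$ by collapsing, over each open face, the subtorus generated by these $\nu_v$. Locally it is the reduction of $Y\times\mathbb C^{\dim\Delta+1}$ at the zero level of the functions $f_v-\pi|z_v|^2$, $v\in\Delta$. It is a smooth symplectic manifold.

Periodicity of $\psi-\frac12Q$ gives $f_{v+\ell}\circ g_\ell=f_v$. Hence $L$ acts symplectically on $Y_P$. The action is free and properly discontinuous, because it translates $Bz$. The $T$-action translates $z$, preserves every $f_v$ and commutes with $L$.

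The function $\rho$ is $L$-invariant, hence bounded on $\partial P$. For large $\rho_0$, the set
$$X=\{\rho\le\rho_0\}\subset Y_P/L$$
is compact and connected, and agrees with $E_\gamma$ near its boundary.

**Fixed points.** A point over the open face dual to $\Delta$ is $T$-fixed exactly when $\mathfrak t\oplus0\subset\operatorname{span}\{\nu_v:v\in\Delta\}$. Equivalently,
$$\mathfrak t\text{ is contained in the direction space of }\Delta. \tag{1}$$
No point over the interior of $P$ is fixed. This proves (a).

In case (b), $Y_P$ is toric and $T\subset H$. Over each vertex of $P$ lies one point, whose $H$-weights are dual to the $\nu_v$. One of these weights vanishes on $\mathfrak t$ exactly when the corresponding facet of the simplex satisfies (1). This proves (b). ∎

### Twists

Let $0\neq\delta\in\Lambda\cap\mathfrak t^\perp$ and $s\in\mathbb Q$, with $s\,\omega(\Lambda,\delta)\subset\mathbb Z$. Define the *twist* $\tau_{\delta,s}\in\Gamma$ by
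$$\tau_{\delta,s}(x)=x+s\,\omega(x,\delta)\,\delta .$$
Since $\tau_{m\delta,s}=\tau_{\delta,m^2s}$, we may always take $\delta$ primitive. Call the twist *good* if $s>0$ and $\delta\notin\mathfrak t$.

For $s>0$ and $\delta$ primitive, $\tau_{\delta,s}$ is the monodromy of the cusp $N=\mathbb Z\delta$, $Q(\delta,\delta)=1/s$. The piecewise linear interpolation of $\frac12Q$ at the points of $N$ is admissible. By Proposition 2(a), **every good twist has a filling without fixed points.**

## 4. The closing theorem

**Lemma 3.** *The submonoid $\mathcal G\subset\Gamma^{\rm ab}$ generated by the good twists is a subgroup. It contains the class of every cusp monodromy.*

*Proof.* **Step 1: inverses.** Let $\tau=\tau_{\delta,s}$ be good, with $\delta$ primitive. Since $\delta\notin\mathfrak t=(\mathfrak t^\perp)^\perp$, it lies in a rational symplectic plane $\Pi\subset\mathfrak t^\perp$. Choose a basis $\delta,\delta'$ of $\Pi\cap\Lambda$ with $c=\omega(\delta',\delta)>0$.

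Let $SL_2(\mathbb Z)$ act on $\Pi$ through this basis, and trivially on $\Pi^\perp\supset\mathfrak t$. Then
$$\tau=\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad m=sc\in\mathbb Z_{>0}.$$
Choose a common multiple $q\ge5$ of $c$ and $m$, and let $G$ be the principal congruence subgroup of level $q$. The projection to $\Pi$ along $\Pi^\perp$ is
$$x\mapsto c^{-1}\big(\omega(\delta',x)\delta+\omega(x,\delta)\delta'\big).$$
It maps $\Lambda$ into $c^{-1}(\Pi\cap\Lambda)$. Hence $G$ preserves $\Lambda$, and so $G\subset\Gamma$.

Elements of $G$ have trace congruent to $2$ modulo $q$, so none is elliptic or has trace $-2$. Thus $G$ acts freely on the upper half-plane. It is the fundamental group of the quotient, a compact Riemann surface with finitely many punctures. A positive loop around a puncture represents an element
$$U\begin{pmatrix}1&q\\0&1\end{pmatrix}U^{-1}=\tau_{U\delta,\,q/c},\qquad U\in SL_2(\mathbb Z).$$
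These twists are good, since $q/c$ is a positive integer and $\Pi\cap\mathfrak t=0$. The puncture at infinity gives $\tau^{q/m}$.

The loops around all the punctures sum to zero in first homology. Hence $(q/m)[\tau]+b=0$ for some $b\in\mathcal G$, and
$$-[\tau]=(q/m-1)[\tau]+b\in\mathcal G .$$
So $\mathcal G$ is a group.

**Step 2: all twists.** By Step 1, $\mathcal G$ contains $[\tau_{\delta,s}]$ whenever $\delta\notin\mathfrak t$, for either sign of $s$. Suppose $\delta\in\mathfrak t$. Choose $w\in(\Lambda\cap\mathfrak t^\perp)\setminus\mathfrak t$ with $s\,\omega(\Lambda,w)\subset\mathbb Z$. This is where we use $\dim\mathfrak t<g$. Since $\omega(\delta,w)=0$, direct expansion gives
$$\tau_{\delta,s}=\tau_{\delta+w,\,3s}\ \tau_{\delta+2w,\,-3s}\ \tau_{\delta+3w,\,s}.$$
So $\mathcal G$ contains the class of every twist.

**Step 3: cusps.** Let $(N,Q)$ be a cusp. Apply Smith normal form to the injection $N\to\Lambda^*$, $n\mapsto\omega(\cdot,n)$. This gives a basis $e_i$ of $N$ and positive integers $d_i$ such that the functionals $\omega(\cdot,e_i)/d_i$ are part of a basis of $\Lambda^*$.

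Let $(s_{ij})$ be the inverse of the Gram matrix of $Q$ in this basis. Then
$$Bx=\sum_{i,j}s_{ij}\,\omega(x,e_j)\,e_i .$$
The condition $B\Lambda\subset N$ says that $s_{ij}d_j\in\mathbb Z$. By symmetry, $s_{ij}d_i\in\mathbb Z$ too. So every factor in the identity
$$1+B=\prod_i\tau_{e_i,\,s_{ii}}\prod_{i<j}\tau_{e_i+e_j,\,s_{ij}}\ \tau_{e_i,\,-s_{ij}}\ \tau_{e_j,\,-s_{ij}}$$
satisfies the integrality condition for a twist. By Step 2, $[1+B]\in\mathcal G$. ∎

**Theorem 4.** *Fix a fibre datum. Let $X_1,\dots,X_k$ be fillings, each of a cusp monodromy or of the identity. They embed disjointly in a closed connected symplectic manifold of dimension $2g+2$, with an effective, purely non-Hamiltonian $T$-action whose fixed set is exactly $\bigsqcup X_i^T$.*

*Proof.* Let $\gamma_i$ be the monodromies. By Lemma 3, $-\sum[\gamma_i]$ is a sum of classes of good twists. Add their fixed-point-free fillings to the list and apply Lemma 1. ∎

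## 5. Isolated fixed points

Let $N=\mathbb Z^g$, let $Q$ be an integral inner product, and let $L\subset N$ have finite index. Put
$$\Lambda=N\oplus L,\qquad \omega\big((x,y),(x',y')\big)=Q(y,x')-Q(y',x). \tag{2}$$
Any nonzero proper rational subspace $\mathfrak t\subset N_{\mathbb R}\oplus0$ completes this to a fibre datum. The pair $(N\oplus0,Q)$ is a cusp, with $B(x,y)=(y,0)$ and $B\Lambda=L$.

In this section take $L=N$ and
$$Q(v,v)=\sum_{0\le i<j\le g}c_{ij}(v_i-v_j)^2,\qquad v_0=0,\quad c_{ij}\in\mathbb Z_{>0}. \tag{3}$$
Let $\phi$ be the piecewise linear interpolation of $t^2/2$ at the integers, and put $\psi(v)=\sum c_{ij}\phi(v_i-v_j)$. This function is convex, and $\psi-\frac12Q$ is $N$-periodic.

Its domains of linearity are the chambers of the hyperplanes $v_i-v_j\in\mathbb Z$. Modulo $N$, these are the simplex with vertices
$$0,\quad e_1,\quad e_1+e_2,\quad\dots,\quad e_1+\dots+e_g$$
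and its images under coordinate permutations. These $g!$ simplices are regular, so $\psi$ is admissible.

Expanding $(\xi,0)$ in the basis $\nu_v$ shows that the weights of the displayed simplex take the following values on $\xi\in\mathfrak t$:
$$\xi_1,\quad \xi_2-\xi_1,\quad\dots,\quad\xi_g-\xi_{g-1},\quad-\xi_g. \tag{4}$$
For the other simplices, permute the $\xi_i$.

**Proof of Theorem C.** Take $g=n-1$. Choose $\xi\in N$ with $0,\xi_1,\dots,\xi_g$ distinct, and a rational hyperplane $\mathfrak t\subset N_{\mathbb R}$ containing $\xi$. The weights (4) are nonzero and sum to zero. Apply Theorem 4 to $k$ copies of the filling from Proposition 2. ∎

**Two fixed points.** Take $g=2$, $k=1$ and $\xi=(a,a+b)$, with $a,b$ coprime and positive. We obtain a non-Hamiltonian circle action on a closed connected symplectic six-manifold with exactly two fixed points. Their weights are $(a,b,-a-b)$ and $(a+b,-b,-a)$.

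**Proof of Corollary D.** The following restrictions on the number of fixed points are known:

- One is impossible, and two requires dimension $2$ or $6$ [PT].
- Three requires dimension $4$ [J1].
- Four is impossible in dimension $10$ [J2].
- The number equals the Euler characteristic, which is even in dimensions $6$ and $10$.

For existence, let $M_{2k}$ be the six-manifold of Theorem C with $\xi=(1,3)$ and $2k$ fixed points. This settles dimension $6$. In dimension $12$, use $M_2\times M_2$. In dimension $10$, multiply $M_2$ by a toric four-manifold with any number $j\ge3$ of fixed points, acted on by a generic circle.

In dimension $8$, start from three examples: $M_2\times S^2$ and $M_4\times S^2$, with weight $4$ on $S^2$, and the circle generated by $\xi=(1,3,6)$ in Theorem C. They have $4$, $8$ and $6$ fixed points. Each has a fixed point with weights $w_1<w_2<w_3<w_4$ and $w_1<0$.

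A small equivariant blow-up replaces this point by four isolated fixed points and keeps the action non-Hamiltonian. One new point has weights $w_1,\,w_2-w_1,\,w_3-w_1,\,w_4-w_1$, so the step can be repeated. Each step adds three points, which gives every $k\ge6$. ∎

**Remark.** In Theorem C the weights sum to zero, so localization gives $c_1c_{n-1}[M]=0$. Under this hypothesis Godinho, Pelayo and Sabatini [GPS] proved the lower bounds $2,6,24,4,12,8$ for the number of fixed points in dimensions $6,8,10,12,14,18$. Our examples and their products attain all six bounds symplectically. The eight-dimensional example is one asked for in [GPS].

## 6. Proof of Theorem B

Adding the relations that define $I$ gives a relation
$$\sum_{i\in I}m_iw_i=0\qquad\text{with all }m_i>0. \tag{5}$$
If $I\neq\emptyset$, we may take $m=(m_i)$ to be a primitive integer vector.

### Part 1

The restrictions $w_j|_{\mathfrak k}$, $j\notin I$, satisfy no nontrivial nonnegative relation. Otherwise a nonnegative combination of these $w_j$ would lie in the span of the $w_i$, $i\in I$, and adding a large multiple of (5) would contradict the definition of $I$. By separation, some integral $\eta\in\mathfrak k$ has $w_j(\eta)>0$ for all $j\notin I$.

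Let $Z$ be the component of the fixed set of $\exp\mathfrak k$ through the given point. It has dimension $2|I|$, and $\eta$ has positive weights on its normal bundle.

Suppose an integral $\xi\in\mathfrak t$ is Hamiltonian on $Z$. At a minimum of its Hamiltonian on $Z$, the circle generated by $\xi+j\eta$ has no negative weights for all large integers $j$. By (F1), these vectors lie in $\mathfrak t_{\rm ham}$, and hence so does $\xi$.

This applies to all integral $\xi\in\mathfrak k$, since they act trivially on $Z$. If $d(W)\le1$, then $T$ acts on $Z$ through an effective torus of dimension at least $|I|-1$. By (F2), the argument then applies to all integral $\xi\in\mathfrak t$. ∎

### Part 2

We need a periodic form of toric resolution of singularities [KKMS].

**Lemma 5.** *Let $\Delta\subset\mathbb R^g$ be a regular simplex and let $Q$ be the standard inner product. For some finite-index $L\subset\mathbb Z^g$, there is an admissible function whose triangulation contains $\Delta$.*

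*Proof.* Let $\mathcal Z$ be the set of $L$-translates of the vertices of $\Delta$. Choose $L$ so sparse that the closed circumscribed ball of $\Delta$ contains no other point of $\mathcal Z$. Let $\psi$ be the lower convex envelope of $\frac12Q|_{\mathcal Z}$. Then $\psi-\frac12Q$ is periodic. The domains of linearity of $\psi$ are the Delaunay cells of $\mathcal Z$, and $\Delta$ is one of them. Keeping these cells, shrink $L$ so that no cell meets a nontrivial $L$-translate of itself.

For any rational point $v$, we can now make simultaneous star subdivisions at all points of $v+L$. The new cells are the domains of linearity of the convex function $\psi-\varepsilon\chi$, for small $\varepsilon>0$. Here $\chi$ is affine on the new cells, equals $1$ on $v+L$, and vanishes at all other vertices. Doing this at each orbit of vertices in turn produces a triangulation that still contains $\Delta$.

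Suppose the vectors $\nu_i$ of some $g$-simplex span a sublattice of index greater than one. Choose a primitive lattice vector $\nu_v=\sum a_i\nu_i$ with $0\le a_i<1$. Then $v\notin\Delta$, because the vectors of any face of $\Delta$ are part of a lattice basis. Subdividing at $v+L$ replaces each affected simplex by simplices of strictly smaller index. There are finitely many orbits of simplices, so the process terminates. ∎

If $\mathfrak k=\mathfrak t$, take $(S^2)^n$ with $T$ rotating the $j$th factor with weight $w_j$.

Otherwise, let $T'$ be the image of $T$ in $U(1)^I$ under the weights $w_i$, $i\in I$. By (5), its Lie algebra $\mathfrak t'$ lies in $N_{\mathbb R}$, where $N=\ker(m:\mathbb Z^I\to\mathbb Z)$ has rank $g=|I|-1$. The hypothesis $d(W)\ge2$ says precisely that $\dim\mathfrak t'<g$.

Split $\mathbb Z^I=N\oplus\mathbb Z$ so that $m$ is the last coordinate. The standard basis vectors become $m_i(-v_i,1)$, and the $v_i$ are the vertices of a regular simplex $\Delta$. Apply Lemma 5, then Proposition 2 with the datum (2), and then Theorem 4. This gives a purely non-Hamiltonian $T'$-manifold $M'$. The fixed point corresponding to $\Delta$ has weights $w_i$, $i\in I$.

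Finally take $M'\times\prod_{j\notin I}S^2$, with $T$ rotating the $j$th sphere with weight $w_j$. It has a fixed point with tangent representation $W$, and
$$\mathfrak t_{\rm ham}=\ker(\mathfrak t\to\mathfrak t')=\mathfrak k.\qquad∎$$

## 7. Proof of Theorem A

For a positive integer $D$, consider the fibre datum
$$A=(\mathbb R/\mathbb Z)^4,\qquad\omega=D\,dx\wedge dy+dt\wedge dz,\qquad\mathfrak t=\mathbb R\,\partial_z. \tag{6}$$
Toric fillings will supply fixed points, spheres and tori. For higher genus we adapt McDuff's method [Mc] of gluing the two ends of a Hamiltonian piece.

**Proposition 6.** *For the datum (6) and every $m\ge1$, the identity has a filling whose fixed set is a connected surface of genus $m+1$.*

*Proof.* **Step 1: the reduced space.** Let $S$ be the torus $(\mathbb R/\mathbb Z)^2$, with coordinates $p,q$, minus a small open disc away from the circles $p=0$ and $q=0$. Choose closed one-forms $\alpha,\beta$ that equal $dp,dq$ near these circles and vanish near $\partial S$. Put $R=S\times T^2_{x,y}$. All cohomology of $R$ below is relative to $\partial R$. The integral groups are torsion-free.

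A product of Dehn twists along the two circles gives an area-preserving diffeomorphism $f$ of $S$, equal to the identity near $\partial S$, with trace $1$ on $H^1(S,\partial S)$. Put $F=f\times\mathrm{id}$.

Identify $H^1(S,\partial S)\otimes H^1(T^2)$ with the span of the forms $\alpha\wedge dx$, $\alpha\wedge dy$, $\beta\wedge dx$, $\beta\wedge dy$. The map $\zeta$ induced by $F$ on this space satisfies $\zeta^2-\zeta+1=0$. Define the integral classes
$$c=\alpha\wedge dy+m\,\beta\wedge dx,\qquad e=c-\zeta c .$$
Then
$$\zeta c=c-e,\qquad\zeta(e-c)=e. \tag{7}$$

Put $\sigma=K\,dp\wedge dq+D\,dx\wedge dy$ and $\sigma_t=\sigma+c+te$. Let $\eta$ range over the convex hull of the forms $c+te$ and $F^*(c+t(e-c))$, $|t|\le2$. Since $\sigma\wedge\eta=0$, we can fix $K$ so large that every $\sigma+\eta$ is symplectic.

**Step 2: the surface.** The torus $\{p=y=0\}$ and the $m$ tori $\{q=0,\ x=j/m\}$ are $\sigma_0$-symplectic. Their union is Poincaré dual to $c$ and has $m$ double points.

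Near a double point, define a constant complex structure by $J\partial_p=\partial_y$ and $J\partial_q=(K/D)\partial_x$. One checks that $\sigma(v,Jv)=0$ and $c(v,Jv)>0$ for $v\neq0$. So $\sigma_0$ tames $J$, and both branches are complex lines. Smooth each node in the usual way, replacing $z_1z_2=0$ by $z_1z_2=\epsilon$ and cutting off. We get a connected symplectic surface $C$ of genus $m+1$, dual to $c$.

**Step 3: making $C$ fixed.** Let $Z\to R$ be a circle bundle with connection form $\kappa$, such that $d\kappa=e$ and $\kappa=dz$ in a trivialization near $\partial R$. On $Z\times(-2,2)$ the form
$$\Omega=\sigma_0+d(t\kappa)=\sigma_t+dt\wedge\kappa$$
is symplectic. The circle acts freely with momentum map $t$.

For small $\varepsilon_0$, the invariant submanifold $Z_C=Z|_C\times(-\varepsilon_0,\varepsilon_0)$ is symplectic. Its normal bundle is the pullback of the normal bundle of $C$. By the equivariant symplectic neighbourhood theorem, a neighbourhood of $Z_C$ is modelled on a disc bundle in this pullback, with form $\Omega|_{Z_C}+d(r\lambda)$. Here $r$ is $\pi$ times the squared radius, and $\lambda$ is a connection form on the normal circle bundle of $C$. The function $r$ generates the normal rotation, which commutes with our circle action.

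Take $\varepsilon>0$ small, restrict to $t<2\varepsilon$, and make the symplectic cut $r-t\ge0$. That is, remove $\{r<t\}$ and collapse, on $\{r=t\}$, the free circle action generated by $r-t$. The original circle acts on the resulting manifold with fixed set $\{r=t=0\}/S^1=C$, and acts freely elsewhere. The levels $t<0$ are unchanged.

For $t>0$, the new reduced space is the cut of $(R,\sigma_t)$ along $r\ge t$. Identify it with $R$ by the radial map $r\mapsto r+t\chi(r)$, where $\chi$ is a fixed cutoff function equal to $1$ near $0$. The reduced form becomes
$$\sigma_t'=\sigma_t+t\,d(\chi(r)\lambda).$$
The smooth closed form $d(\chi\lambda)$ has fibre integral $-1$, so it represents $-c$. Hence $\sigma'_t$ is cohomologous to $\sigma+c+t(e-c)$, and $\sigma_t'\to\sigma_0$ as $t\to0$.

By the Duistermaat–Heckman formula, the positive levels have Euler class $e-c$. The formula holds relative to $\partial R$, because everything is a product there.

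**Step 4: gluing the ends.** For small $\varepsilon$, the segment from $\sigma'_\varepsilon$ to $\sigma+c+\varepsilon(e-c)$ consists of cohomologous symplectic forms. By (7), the pullback of the latter form by $F$ is cohomologous to
$$\sigma+(c-e)+\varepsilon e=\sigma_{\varepsilon-1}.$$
The segment between these last two forms is symplectic by the choice of $K$.

Moser's theorem now gives a diffeomorphism $\Phi$ with $\Phi^*\sigma'_\varepsilon=\sigma_{\varepsilon-1}$, isotopic to $F$ relative to a neighbourhood of $\partial R$. By (7) again, $\Phi^*(e-c)=e$ in cohomology. So $\Phi$ lifts to an isomorphism of circle bundles from level $\varepsilon-1$ to level $\varepsilon$, equal to the identity near the boundary.

This isomorphism preserves the restricted two-forms. By the equivariant coisotropic neighbourhood theorem, it extends to an equivariant symplectomorphism of neighbourhoods, which is $t\mapsto t+1$ near the boundary. Use it to glue the two ends of $\{\varepsilon-1\le t\le\varepsilon\}$.

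Near its boundary, the result is the symplectic product of $A$ with a collar of $\partial S$. It is therefore a filling of the identity, with fixed set $C$. ∎

**Existence in Theorem A.** We first arrange that all the fillings have the same fibre datum. Put $\xi^0=(1,0)$ and $\xi^j=(a_j,a_j+b_j)$ for $1\le j\le k$. Let
$$Q_1=\begin{pmatrix}1&-1\\-1&2\end{pmatrix},\qquad Q=\mathrm{Id}+bQ_1,$$
where $b>0$ is divisible by all the integers $\det(\xi^j,Q_1\xi^j)$, $0\le j\le k$. These integers are nonzero because $Q_1$ has irrational eigenvalues. The form $Q$ is of type (3), with $c_{01}=1$, $c_{02}=1+b$ and $c_{12}=b$.

Each vector $Q\xi^j$ is primitive. Indeed, a prime dividing it divides $\det(Q\xi^j,Q_1\xi^j)=\det(\xi^j,Q_1\xi^j)$. It then divides $b$, and hence the primitive vector $\xi^j$, which is impossible.

So in the lattice (2) with $L=N=\mathbb Z^2$, some vector pairs to $1$ with $\xi^j$. The plane spanned by these two vectors splits off over $\mathbb Z$. Its orthogonal complement has rank two and Pfaffian $D=\det Q$. Thus each of these fibre data is isomorphic to (6), with $\xi^j$ corresponding to $\partial_z$.

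For this one datum we now have fillings with each required fixed set.

- **Two points.** For $j\ge1$, the filling of §5 with $\xi=\xi^j$ has two fixed points, with weights $\pm(a_j,b_j,-a_j-b_j)$.
- **A sphere.** Use the same filling with $\xi=\xi^0$. Exactly one orbit of edges satisfies (1), and a sphere lies over the dual edge of $P$. Its poles correspond to the two distinct orbits of triangles. It therefore embeds in the quotient and is the whole fixed set.
- **A torus.** Use the cusp $N=\mathbb Z\partial_z$ with $Q(\partial_z,\partial_z)=1$, so that $L=N$. There is one orbit of edges. By (1), the fixed set is the two-torus $(\ker B/\Lambda_0)/(N_{\mathbb R}/N)$.
- **A surface of genus at least two.** Use Proposition 6.

Theorem 4 assembles any finite collection of these fillings without adding fixed points.

**Necessity in Theorem A.** The fixed components of a circle action on a symplectic six-manifold $M$ are symplectic, hence orientable and even-dimensional. If one has dimension at least four, then (F1), applied to the action or its inverse, shows that the action is Hamiltonian. Otherwise the fixed set consists of orientable surfaces and points. The number of points is even, because $\chi(M^{S^1})=\chi(M)$ is even. ∎
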